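# Minors, unitary cycles, and higher Cayley identities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every Young diagram defines a product of determinantal ideals on the space of rectangular, symmetric, or skew-symmetric matrices. We prove a Cayley type identity for this product and find all roots of its Bernstein–Sato polynomial. For minors of a rectangular matrix and for Pfaffians, of any size, we compute the polynomial completely. We also prove the strong monodromy conjecture for all invariant ideals on the three spaces.

## 1. Introduction

**1.1.** Let $x=(x_{ab})$ be a generic $n\times n$ matrix. The Cayley identity
$$\det(\partial_{ab})\,\det(x)^{s+1}=(s+1)(s+2)\cdots(s+n)\,\det(x)^s \tag{1.1}$$
is a classical corollary of the Capelli identity, see [HU]. Okounkov [Ok1, Ok2] extended the Capelli identity from a column to an arbitrary Young diagram. Here we do the same for (1.1). A diagram defines an ideal rather than one polynomial, so we need the Bernstein–Sato equation of an ideal.

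Let $X$ be a complex vector space, and let $\mathcal D$ be the algebra of polynomial differential operators on $X$. Let $I=(f_1,\dots,f_N)$ be a nonzero proper ideal of $\mathbb C[X]$. Put
$$\pi:\mathbb C[t_1,\dots,t_N]\to\mathbb C[X],\quad t_j\mapsto f_j,\qquad \vartheta=\sum_j t_j\frac{\partial}{\partial t_j}.$$
The *Bernstein–Sato polynomial* $b_I$ is the monic polynomial $b$ of least degree such that
$$\pi\, b(\vartheta)=\sum_\alpha D_\alpha\,\pi\,Q_\alpha , \tag{1.2}$$
where $D_\alpha\in\mathcal D$ and the $Q_\alpha$ are polynomial differential operators in $t$ that raise the degree by one. Evaluated on monomials, (1.2) is the equation of Budur, Mustață and Saito [BMS], who showed that $b_I$ does not depend on the generators. We make no shift by the codimension.

**1.2.** From now on $X$ is one of three spaces, with the natural action of a group $G$.

| case | $X$ | $G$ | $c_i$ |
|---|---|---|---|
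| (R) | $n\times m$ matrices, $n\le m$ | $GL(n)\times GL(m)$ | $(n-i)(m-i)$ |
| (S) | symmetric $n\times n$ matrices | $GL(n)$ | $\binom{n-i+1}2$ |
| (A) | skew $m\times m$ matrices, $n=\lfloor m/2\rfloor$ | $GL(m)$ | $\binom{m-2i}2$ |

In case (A), a *block of size $k$* means a $2k\times 2k$ block, and a *minor of size $k$* means the Pfaffian of a principal block of size $k$. Let $I_k$ be the ideal generated by the minors of size $k$. Then $c_i$ is the codimension of the zero set of $I_{i+1}$.

Let $\mu$ be a nonempty Young diagram with at most $n$ rows and with columns of lengths $\mu'_1,\mu'_2,\dots$. Put
$$J_\mu=I_{\mu'_1}I_{\mu'_2}\cdots .$$
For $i=0,\dots,n-1$ put
$$a_i=\mu_{i+1}+\dots+\mu_n,\qquad g_i=\begin{cases}n-i,&\mu_{i+1}=\mu_n,\\ 1,&\mu_{i+1}>\mu_n,\end{cases}$$
and define
$$B_\mu(s)=\prod_{i=0}^{n-1}\ \prod_{\substack{0\le k<a_i\\ g_i\mid k}}(a_is+c_i+k). \tag{1.3}$$

**1.3.** Our first result is a Cayley identity for every diagram.

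**Main Theorem.** *Equation (1.2) for the ideal $J_\mu$ has a solution with $b=B_\mu$. Moreover, every root of $B_\mu$ is a root of the Bernstein–Sato polynomial of $J_\mu$.*

If $\mu=(1^n)$, the roots of $B_\mu$ are simple, and for square matrices we recover the polynomial in (1.1). For a shorter column multiple roots can occur.

**Theorem A.** *Let $1\le r<n$. In cases (R) and (A),*
$$b_{I_r}(s)=\prod_{i=0}^{r-1}\Big(s+\Big\lceil\frac{c_i}{r-i}\Big\rceil\Big)\ \prod_\alpha(s+\alpha),$$
*where $\alpha$ runs over the distinct non-integers of the form $(c_i+k)/(r-i)$ with $i,k\ge0$ and $i+k<r$.*

*In case (S), the roots in $\frac12+\mathbb Z$ have the same multiplicities in $b_{I_r}$ as in $B_{(1^r)}$, and the roots outside $\frac12\mathbb Z$ are simple.*

For example, the $3\times3$ minors of a $5\times5$ matrix have the polynomial
$$(s+8)\left(s+\tfrac{25}3\right)\left(s+\tfrac{17}2\right)\left(s+\tfrac{26}3\right)(s+9)^2 .$$

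Now let $I$ be any nonzero proper $G$-invariant ideal. It has generators with integer coefficients, so we can form the Igusa zeta function
$$Z_p(s)=\int_{X(\mathbb Z_p)}\max_j|f_j(x)|_p^{\,s}\,dx .$$
The strong monodromy conjecture of Igusa, Denef and Loeser [Ig, DL] predicts that its poles come from the roots of $b_I$.

**Theorem B.** *The strong monodromy conjecture holds for every invariant ideal $I$: for all but finitely many $p$, the real part of each pole of $Z_p(s)$ is a root of $b_I$. The same is true for the motivic zeta function, in the sense stated in 6.1.*

Two questions remain open. We do not determine the multiplicities for a general diagram $\mu$, nor the multiplicities of the integer roots of $b_{I_r}$ in case (S).

**1.4.** The closest earlier work is that of Lőrincz, Raicu, Walther and Weyman [LRWW]. They computed $b_{I_n}$ in cases (R) and (A), that is, for maximal minors and submaximal Pfaffians, and deduced the strong monodromy conjecture for these ideals. There the products of $s$ generators span an irreducible $G$-module, on which Capelli operators are scalars. This fails for $1<r<n$, where we know only of values found by computer in small cases.

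The numbers $c_i/(r-i)$ appear in the work of Johnson [Jo] on multiplier ideals and of Docampo [Do] on zeta functions. For monomial ideals, the statement of Theorem B is due to Howald, Mustață and Yuen [HMY], and our count of possible poles follows theirs. Detecting roots by integrals over cycles is an idea of Malgrange and Loeser [Ma, Lo]. Bounding poles of real integrals by roots goes back to Bernstein [Be].

Section 2 gives two criteria valid for any ideal. Section 3 constructs the operators and cycles to which we apply them. The three theorems are proved in Sections 4, 5 and 6.

## 2. Two criteria

**2.1.** Let $\mathcal B$ be the space of all maps of the form of the right-hand side of (1.2). It is stable under $\mathcal D$ on the left and under $\vartheta$ on the right.

Call a linear map $T:\mathbb C[t]\to\mathbb C[X]$ *differential* if it is a finite sum
$$T=\sum_\beta h_\beta\,\pi\,\partial_t^\beta,\qquad h_\beta\in\mathbb C[X].$$
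By the chain rule, $D\pi Q$ is differential for any polynomial differential operators $D$ and $Q$.

**Lemma.** *Suppose that $T$ is differential and takes forms of degree $d$ into $I^{d+1}$ for every $d\ge0$. Then $T\in\mathcal B$.*

*Proof.* Extend $T$ by $\mathbb C[X]$-linearity. Then
$$\beta!\,h_\beta=T\big((t-f)^\beta\big)\in I^{|\beta|+1}.$$
Hence $h_\beta\pi\partial_t^\beta$ is a sum of terms $h\,\pi\,t^\gamma\partial_t^\beta$ with $h\in\mathbb C[X]$ and $|\gamma|=|\beta|+1$. ∎

**2.2.** For a function $\Phi(x,t)$ put $\pi\Phi=\Phi(x,f(x))$. Fix an equation (1.2) with $b=b_I$, and put $R=\sum D_\alpha^*Q_\alpha$, where the star denotes the formal adjoint. Let $x_e$ be the coordinates on $X$, and let $\partial_e=\partial/\partial x_e$. There are polynomial differential operators $R_e$ in $(x,t)$ such that
$$\pi\,b_I(\vartheta)\Phi-\pi R\Phi=\sum_e\partial_e(\pi R_e\Phi). \tag{2.1}$$
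Indeed, for a polynomial $\Phi=h(x)\psi(t)$ this is (1.2) multiplied by $h$ and integrated by parts. Both sides are finite combinations of the functions $\pi\partial_x^\alpha\partial_t^\beta\Phi$, so (2.1) holds for every smooth $\Phi$.

We apply it to functions
$$\Phi=h\prod_jF_j^{\alpha_j},\qquad \sigma=\sum_j\alpha_j\deg F_j . \tag{2.2}$$
Here $h\in\mathbb C[X]$, the exponents $\alpha_j$ are rational, each $F_j\in\mathbb C[X][t]$ is homogeneous in $t$, and $\deg$ is the degree in $t$.

Let $\Gamma$ be a closed oriented manifold of real dimension $\dim_{\mathbb C}X$. Let $x_\varepsilon:\Gamma\to X$ be smooth maps such that, uniformly as $\varepsilon\to0$,
$$x_\varepsilon=O(1),\quad f(x_\varepsilon)=O(\varepsilon^a),\quad x_\varepsilon^*dx=O(\varepsilon^c),\quad |\pi F_j(x_\varepsilon)|\ge \mathrm{const}\cdot\varepsilon^{a\deg F_j}, \tag{2.3}$$
with a positive constant. Assume that a continuous branch of $\prod F_j^{\alpha_j}$ is chosen along each $x_\varepsilon$.

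**Lemma.** *If $a(\sigma+1)+c>0$ and $\int_\Gamma x_\varepsilon^*(\pi\Phi\,dx)$ does not tend to zero, then $b_I(\sigma)=0$.*

*Proof.* We have $\vartheta\Phi=\sigma\Phi$. By (2.1) and the Stokes formula,
$$b_I(\sigma)\int_\Gamma x_\varepsilon^*(\pi\Phi\,dx)=\int_\Gamma x_\varepsilon^*(\pi R\Phi\,dx).$$
The function $R\Phi$ is a polynomial times a product of powers of the $F_j$, and it is homogeneous of degree $\sigma+1$ in $t$. By (2.3) the right-hand side is $O(\varepsilon^{a(\sigma+1)+c})$, which tends to zero. ∎

## 3. Minors and cycles

**3.1.** We recall some standard facts. Let $\Delta_k$ be the leading principal minor of size $k$. For a diagram $\lambda$ with at most $n$ rows put
$$\Delta_\lambda=\prod_k\Delta_k^{\lambda_k-\lambda_{k+1}}.$$
The polynomial $\Delta_\lambda$ generates an irreducible $G$-module $V_\lambda$. These modules are pairwise non-isomorphic, and $\mathbb C[X]=\bigoplus V_\lambda$, see [HU]. The module $M_k=V_{(1^k)}$ is the span of all minors of size $k$. We put $M_0=\mathbb C$ and $M_{-1}=M_{n+1}=0$, and we write $u_+=\max(u,0)$.

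**Theorem** ([DEP] for (R), [Ab] for (S), [AD] for (A)). *A product of minors of sizes $j_1,j_2,\dots$ belongs to $J_\mu$ whenever*
$$\sum_l(j_l-i)_+\ge a_i,\qquad i=0,\dots,n-1. \tag{3.1}$$

Since $J_\mu^d=J_{d\mu}$, this also applies to powers of $J_\mu$.

Gauss elimination writes a generic matrix as
$$x=u\cdot\operatorname{diag}(y_1,\ y_1y_2,\ \dots,\ y_1\cdots y_n), \tag{3.2}$$
where $u$ runs over a unipotent subgroup of $G$. In case (A) a diagonal entry $y$ stands for the block $\left(\begin{smallmatrix}0&y\\-y&0\end{smallmatrix}\right)$. In these coordinates
$$dx=\pm\prod_k y_k^{c_{k-1}-1}\,dy\,du . \tag{3.3}$$
Every minor of size $k$ is divisible by the monomial $\Delta_k$ in the coordinates $(u,y)$. Hence $V_\lambda$ generates the principal ideal $(\Delta_\lambda)$ there.

**3.2.** Fix $0\le i\le n$. Let $A$ be the leading block of size $i$, and let $S$ be its Schur complement:
$$x=\begin{pmatrix}A&X_{12}\\X_{21}&X_{22}\end{pmatrix},\qquad S=X_{22}-X_{21}A^{-1}X_{12}.$$
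If $A^{-1}$ and $S$ are padded with zeros, then
$$xA^{-1}x=x-S. \tag{3.4}$$
The matrix $S$ has $c_i$ independent entries $S_e$, and $\partial_eS_e=1$. The entries of $\Delta_iA^{-1}$ lie in $M_{i-1}$. The product of $\Delta_i$ with a minor of $S$ of size $k$ lies in $M_{i+k}$.

For an $X$-valued function $y$ put $\nabla_y=\sum y_e\partial_e$. In particular, $\nabla_x$ is the Euler operator. For a matrix $\xi$ whose transpose lies in $X$, put
$$K_\xi(s)=\nabla_{x\xi x}-s\langle\xi,x\rangle .$$
Here $\langle\xi,x\rangle=\operatorname{tr}\xi x$, with an extra factor $\frac12$ in case (A). These are the classical generators of the fractional linear transformations of $X$.

**Lemma.** (a) *For constant $\xi$ we have $K_\xi(1)M_j\subset M_{j+1}$.*

(b) *Put $\eta=\Delta_iA^{-1}$. Then $K_\eta(s)$ is a sum of operators $qK_\xi(s)$ with $q\in M_{i-1}$ and $\xi$ constant, and*
$$\sum_e\partial_e\circ\Delta_iS_e=\Delta_i(\nabla_S+c_i)=\Delta_i(\nabla_x-is+c_i)-K_\eta(s). \tag{3.5}$$

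(c) *For $q\in M_j$,*
$$\Delta_i\nabla_S\,q-(j-i)_+\Delta_i\,q\ \in\ \begin{cases}M_{i+1}M_{j-1},&j\le i,\\ M_{i-1}M_{j+1},&j>i.\end{cases}$$

*Proof.* By equivariance it is enough to check (a) on $\Delta_j$, for all $\xi$. Take $i=j$ in (3.4). Then
$$\nabla_{x\xi x}\Delta_j=\Delta_j\langle A^{-1},x\xi x\rangle=\Delta_j\langle\xi,x-S\rangle .$$
So $K_\xi(1)\Delta_j=-\Delta_j\langle\xi,S\rangle$, which lies in $M_{j+1}$.

The first equality in (3.5) is the Leibniz rule. The second follows from (3.4) and $\langle A^{-1},x\rangle=i$.

For $j\le i$, claim (c) holds because $\Delta_iS_e\in M_{i+1}$ and $\partial_eq\in M_{j-1}$. For $j>i$, formula (3.5) with $s=1$ gives
$$\Delta_i\nabla_Sq=(j-i)\Delta_iq-K_\eta(1)q,$$
and we apply (a). ∎

**3.3.** Let $I$ be the ideal generated by the modules $V_\lambda$, where $\lambda$ runs over a finite set $\Lambda$. For an integer vector $v$ with $0=v_0\le v_1\le\dots\le v_n$ put
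$$a(v)=\min_{\lambda\in\Lambda}\sum_k\lambda_kv_k,\qquad c(v)=\sum_kc_{k-1}(v_k-v_{k-1}),\qquad |v|=\sum_k v_k .$$
Let $\Lambda(v)$ be the set of $\lambda$ at which the minimum is attained.

Divide $\{1,\dots,n\}$ into the maximal segments $\Sigma_0,\dots,\Sigma_d$ on which $v$ is constant. Here $\Sigma_0$ is the segment where $v=0$, and it may be empty. Let $|\lambda|_j$ be the sum of the parts of $\lambda$ over $\Sigma_j$. Call $v$ *essential* if $a(v)>0$ and the vectors
$$(|\lambda|_1,\dots,|\lambda|_d),\qquad\lambda\in\Lambda(v),$$
span $\mathbb Q^d$.

**Proposition.** *Let $v$ be essential, and let $l\ge0$ be an integer with $l|v|<a(v)$. Then*
$$-\frac{c(v)+l|v|}{a(v)}$$
*is a root of $b_I$.*

*Proof.* Take bases of the modules $V_\lambda$ as the generators $f$. The segments define a block diagonal subgroup $L\subset G$ and a block lower unitriangular subgroup $U\subset G$. The last $m-n$ columns in case (R), and the last index in case (A) with odd $m$, form one extra block. A generic matrix has a unique expression
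$$x=u\cdot\operatorname{diag}(A_0,\dots,A_d),\qquad u\in U.$$
Let $\delta_j$ be the determinant, or the Pfaffian, of $A_j$. Note that $\delta_0$ is a polynomial in $x$. We first express the monomials in the $\delta_j$, and then coordinates on $U$, through $x$ and $f$.

Let $\bar\lambda$ be obtained from $\lambda$ by averaging over each segment. We claim that for some $e_\lambda>0$ the polynomial
$$F_\lambda=\Delta_{e_\lambda\bar\lambda}=\prod_j\delta_j^{\,e_\lambda|\lambda|_j/|\Sigma_j|}$$
is a form of degree $e_\lambda$ in elements of $V_\lambda$. Let $W\subset V_\lambda$ be the $L$-module generated by $\Delta_\lambda$. Its elements are $U$-invariant and homogeneous of degree $|\lambda|_j$ in $A_j$. Let $\varphi\in W^*$ be the evaluation at $\operatorname{diag}(1,\dots,1)$; it is nonzero.

The unitary elements of $L$ which fix this matrix act irreducibly on each block. So the value of the moment map at $\varphi$ is scalar on each block, and it vanishes on the Lie algebra of $[L,L]$. By the Kempf–Ness theorem [KN], the $[L,L]$-orbit of $\varphi$ is closed. Therefore some homogeneous $[L,L]$-invariant of positive degree $e_\lambda$ does not vanish at $\varphi$. It gives a nonzero function of the blocks which is $[L,L]$-invariant and has degree $e_\lambda|\lambda|_j$ in $A_j$. Such a function is a multiple of $F_\lambda$, which proves the claim.

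Since $v$ is essential, every monomial in $\delta_0,\dots,\delta_d$ with rational exponents is a product of rational powers of $\delta_0$ and of the $F_\lambda$ with $\lambda\in\Lambda(v)$.

Next put
$$\Delta_\nu=\delta_0\prod_{\lambda\in\Lambda(v)}F_\lambda .$$
The diagram $\nu$ is constant on each segment. It drops strictly after $\Sigma_0$ because of the factor $\delta_0$. It drops strictly after every other segment, and is positive on the last one, because otherwise the vectors $(|\lambda|_1,\dots,|\lambda|_d)$ would lie in a hyperplane.

Let $\chi$ be the character by which the Lie algebra of $L$ acts on $\Delta_\nu$, extended by zero on the off-diagonal blocks. Let $\zeta$ run over the root vectors opposite to those of $U$, and put $z_\zeta=(\zeta\Delta_\nu)/\Delta_\nu$. At a block diagonal matrix the logarithmic derivative of $\Delta_\nu$ along the Lie algebra of $G$ is $\chi$. By $U$-invariance,
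$$z_\zeta=\chi\big(\operatorname{Ad}(u^{-1})\zeta\big).$$
These functions depend only on $u$ and vanish at $u=1$. They are local coordinates there, because $\chi$ is nonzero on each coroot that joins two different blocks. Since $\zeta$ preserves each $V_\lambda$, both $\Delta_\nu$ and $\zeta\Delta_\nu$ are forms of degree $\sum e_\lambda$ in $f$ with coefficients in $\mathbb C[X]$.

Let $d^*A_j$ be the invariant volume form, that is, $dA_j$ divided by a rational power of $\delta_j$. The Jacobian of the coordinates $(u,A_0,\dots,A_d)$ is a monomial in the $\delta_j$. So there is a product $\Psi$ of rational powers of $\delta_0$ and the $F_\lambda$ such that
$$\Psi\,\Delta_n^l\,dx=\mathrm{const}\cdot du\prod_j d^*A_j .$$
The function $\Phi=\Psi\Delta_n^l/\prod z_\zeta$ has the form (2.2) with $h=\Delta_n^l$.

Consider the cycle on which all $|z_\zeta|$ equal a small constant, and $A_j$ is $\varepsilon^{v_k}$, $k\in\Sigma_j$, times a unitary matrix of the given symmetry type. Pass to a finite connected cover $\Gamma$ on which $\Psi$ is single-valued. By 3.1, conditions (2.3) hold with $a=a(v)$ and $c=c(v)$. The form
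$$\pi\Phi\,dx=\mathrm{const}\cdot\frac{du}{\prod z_\zeta}\prod_jd^*A_j$$
does not depend on $\varepsilon$. Counting powers of $\varepsilon$, we get $a\sigma+l|v|+c=0$, and so $a(\sigma+1)+c>0$.

The integral of this form is nonzero. The first factor contributes a nonzero residue. The unitary matrices of a given type form a totally real homogeneous submanifold of maximal dimension, on which $d^*A_j$ is a nonzero multiple of an invariant volume form. Now Lemma 2.2 applies. ∎

## 4. Proof of the main theorem

**4.1.** We treat minors of all sizes at once. Let $\mathcal S$ be the symmetric algebra of $M_1\oplus\dots\oplus M_n$, and let $\rho:\mathcal S\to\mathbb C[X]$ be the natural homomorphism. Write $[q]$ for the element of $\mathcal S$ defined by $q\in M_j$, and put $[1]=1$.

Let $\vartheta_j$ be the Euler operator in the variables from $M_j$, and put
$$o_i=\sum_j(j-i)_+\vartheta_j .$$
Let $Q$ be a differential operator on $\mathcal S$ which is homogeneous of degree $d_j$ in the variables from $M_j$, for each $j$. Its *weight* is the vector $(k_0,\dots,k_{n-1})$ with $k_i=\sum_j(j-i)_+d_j$. Putting $k_n=0$, we have
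$$o_iQ=Q(o_i+k_i),\qquad d_j=k_{j-1}-2k_j+k_{j+1}\quad(0<j<n). \tag{4.1}$$

**Lemma.** *Let $0\le i<n$, and suppose that $i=0$ or $d_i>0$. Then $\rho\,Q\,(o_i+c_i+k_i)$ is a sum of terms $D\rho Q'$, where $D\in\mathcal D$ and the weight $k'$ of $Q'$ satisfies $k'\ge k$ and $k'_i>k_i$.*

For $i=0$ this is the Euler formula $\sum\partial_e\circ x_e=\nabla_x+c_0$. The general case is the Euler formula in the directions transversal to the zero set of $I_{i+1}$.

*Proof.* First let $Q=[\Delta_i]$, so that $k_i=0$. By Lemma 3.2(c) the derivation $\Delta_i\nabla_S$ lifts to $\mathcal S$:
$$\Delta_i\nabla_S\,\rho=\rho\Big([\Delta_i]\,o_i+\sum_jQ_j\Big).$$
Here $Q_j$ is a derivation which replaces a variable of size $j$ by products of variables of sizes $i+1,\,j-1$ if $j\le i$, and of sizes $i-1,\,j+1$ if $j>i$. By (3.5),
$$\rho\,[\Delta_i]\,(o_i+c_i)=\sum_e\partial_e\,\rho\,[\Delta_iS_e]-\sum_j\rho\,Q_j . \tag{4.2}$$
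The weight of $[\Delta_iS_e]$ exceeds that of $[\Delta_i]$ by the indicator function of $\{0,\dots,i\}$. The weight of a nonzero $Q_j$ exceeds it by the indicator function of the segment with ends $i$ and $j$. So (4.2) has the required form.

Since $M_i$ is irreducible, the $G$-translates of (4.2) prove the lemma for all $Q=[q]$ with $q\in M_i$.

Now write a general $Q$ in normal order, with the variables to the left of the derivatives. By the hypothesis it is a sum of homogeneous products $[q]Q''$ with $q\in M_i$. The operator $o_i$ commutes with $[q]$, so
$$Q\,(o_i+c_i+k_i)=\sum[q]\,(o_i+c_i)\,Q''.$$
This reduces the claim to the previous case. ∎

**4.2.** Take as generators of $J_\mu$ all products of minors of sizes $\mu'_1,\mu'_2,\dots$. Then $\pi=\rho\iota$, where $\iota:\mathbb C[t]\to\mathcal S$ sends each $t_j$ to the corresponding product of variables. We have $o_i\iota=\iota\,a_i\vartheta$.

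We claim that for every homogeneous $Q$ of weight $k\ge0$,
$$\rho\,Q\,\iota\ \prod_{i=0}^{n-1}\ \prod_{\substack{k_i\le l<a_i\\ g_i\mid l}}(a_i\vartheta+c_i+l)\ \in\ \mathcal B. \tag{4.3}$$
For $Q=1$ this is the first assertion of the theorem. We use induction on $\sum(a_i-k_i)_+$.

Suppose that $k\ge a$. The map $\rho Q\iota$ is differential by the chain rule, and by (3.1) it takes forms of degree $d$ into $J_\mu^{d+1}$. So it lies in $\mathcal B$ by Lemma 2.1.

Suppose now that $k\not\ge a$, and put $a_n=0$. Call an index $i$ *admissible* if $k_i<a_i$ and either $i=0$ or $d_i>0$. Admissible indices exist. Indeed, let $i$ be the last point where $k-a$ attains its minimum, which is negative. If $i>0$, the second difference of $k-a$ at $i$ is positive. The second difference of $a$ is $\mu_i-\mu_{i+1}\ge0$. Hence $d_i>0$ by (4.1).

Let $i$ be the largest admissible index. We may assume that $Q\iota\ne0$. Let us check that $g_i$ divides $k_i$. Only the case $\mu_{i+1}=\mu_n$ needs an argument. Then $\mu$ has no column of length $j$ with $i<j<n$, so the image of $\iota$ involves no variables of these sizes. Hence $d_j\ge0$ for such $j$.

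Thus $k$ is convex on $[i,n]$, while $a$ is linear there, and both vanish at $n$. It follows that $k_j<a_j$ for $i<j<n$. By the choice of $i$, we get $d_j=0$ for these $j$. So $k$ is linear on $[i,n]$, and $k_i=(n-i)k_{n-1}$.

The product in (4.3) therefore contains the factor $a_i\vartheta+c_i+k_i$. By Lemma 4.1, this factor turns $\rho Q\iota$ into a sum of terms $D\rho Q'\iota$ with $k'\ge k$ and $k'_i>k_i$. The remaining factors include the product (4.3) for each $Q'$. The induction hypothesis now gives (4.3).

**4.3.** It remains to show that $\sigma=-(c_i+k)/a_i$ is a root of $b_{J_\mu}$ whenever $0\le k<a_i$ and $g_i\mid k$.

Suppose that $\mu_{i+1}=\mu_n$. The vector $v=(0^i,1^{n-i})$ is essential, and
$$a(v)=a_i,\qquad c(v)=c_i,\qquad |v|=n-i=g_i.$$
So the claim follows from Proposition 3.3.

Suppose that $\mu_{i+1}>\mu_n$. Then $\mu$ has a column of length $r$ with $i<r<n$. In the notation of 3.2, let $y$ be one independent entry of $S$. Let $z=(z_\alpha)$ consist of the independent entries of $A,X_{12},X_{21}$ and the ratios of the other independent entries of $S$ to $y$. In the coordinates $(y,z)$ we have $dx=\pm y^{c_i-1}dy\,dz$, and every generator of $J_\mu$ is divisible by $y^{a_i}$.

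Consider the generators
$$\frac{\Delta_\mu}{\Delta_r}\,\Delta_i\,q(S),\qquad q\text{ a minor of size } r-i. \tag{4.4}$$
Each of them is $y^{a_i}$ times a polynomial in $z$, and $\Delta_\mu$ is among them.

A square submatrix of $S$ of size $r-i+1$, taken principal in cases (S) and (A), is proportional to the inverse of its adjugate. The entries of the adjugate are minors of size $r-i$. Since $2\le r-i+1\le n-i$, any two independent entries of $S$ are joined by a chain of such submatrices. Hence every ratio of entries of $S$ is a ratio of two forms of equal degree in the generators (4.4).

Choose a generic point $z^0$. We have shown that
$$\Phi=\frac{(\Delta_iy)^k\,\Delta_\mu^\sigma}{\prod_\alpha(z_\alpha-z_\alpha^0)}$$
has the form (2.2) with $h=(\Delta_iy)^k$. Take the torus on which $|y|=\varepsilon$ and all $|z_\alpha-z^0_\alpha|$ equal a small constant. Conditions (2.3) hold with $a=a_i$ and $c=c_i$. We have
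$$\pi\Phi\,dx=\phi(z)\,\frac{dy}y\prod_\alpha\frac{dz_\alpha}{z_\alpha-z_\alpha^0},$$
where $\phi$ is holomorphic and nonzero at $z^0$. So the integral is a nonzero constant. Finally, $a_i(\sigma+1)+c_i=a_i-k>0$. By Lemma 2.2, $\sigma$ is a root. The main theorem is proved. ∎

## 5. Determinantal ideals and the Capelli determinant

In this section $I=I_r$ with $1\le r<n$. By the main theorem, $b=b_I$ divides
$$B(s)=\prod_{\substack{i,k\ge0\\ i+k<r}}\big((r-i)s+c_i+k\big)$$
and has the same roots. Counted with multiplicity, $B$ has $r$ roots in $\mathbb Z$, namely the numbers $-\lceil c_i/(r-i)\rceil$, and $\lfloor r/2\rfloor$ roots in $\frac12+\mathbb Z$. So Theorem A follows from the next two propositions.

**5.1. Proposition.** *Counted with multiplicity, $b$ has at least $r$ integer roots in cases (R) and (A), and at least $\lfloor r/2\rfloor$ roots in $\frac12+\mathbb Z$ in case (S).*

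*Proof.* Take the minors of size $r$ as generators, with $f_1=\Delta_r$. Use the notation of 3.2 with $i=r$, and write
$$x=\begin{pmatrix}1&0\\Y'&1\end{pmatrix}\begin{pmatrix}A&0\\0&S\end{pmatrix}\begin{pmatrix}1&Y\\0&1\end{pmatrix}.$$
The entries of $x$ and the ratios $f_j/f_1$ generate the same algebra as the entries of $A$, $Y$, $Y'$ and $A^{-1}\otimes S$. This follows from three observations.

- By Cramer's rule, the entries of $Y$ and $Y'$ are, up to sign, ratios $f_j/f_1$.
- A nonzero minor of size $r$ of the middle factor, divided by $f_1$, is up to sign a product of minors of $A^{-1}$ and of $S$ of equal sizes. All products of two entries occur in this way.
- The matrix $S$ is recovered by contracting $A^{-1}\otimes S$ with $A$.

Hence there is a polynomial $H$ in $x$, $t/t_1$ and their complex conjugates such that
$$\pi H=\|A\|^2+\|Y\|^2+\|Y'\|^2+\|A^{-1}\|^2\|S\|^2,$$
with Hilbert–Schmidt norms. Moreover, $x$ and $f/f_1$ are bounded by a polynomial in $\pi H$.

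Consider the functions
$$\Phi=|t_1|^{2s}\,t_1^k\,h\,e^{-H}, \tag{5.1}$$
where $h$ is a polynomial in $s$, in $x$ and $t/t_1$, and in the conjugates of $x$ and $t/t_1$. The integral of $\pi\Phi$ over $X$ against Lebesgue measure is holomorphic for $\operatorname{Re}s>-k/2$. We have $\vartheta\Phi=(s+k)\Phi$, and $R\Phi$ has the form (5.1) with $k+1$ in place of $k$.

For large $\operatorname{Re}s$ the functions $\pi R_e\Phi$, extended by zero to $\{f_1=0\}$, are of class $C^1$. They decrease rapidly together with their first derivatives. So the right-hand side of (2.1) has integral zero.

Let $Z(s)$ be the integral of $\pi\Phi$ for a function (5.1) with $k=0$. By iteration, $b(s)b(s+1)\cdots b(s+j-1)Z(s)$ extends holomorphically to $\operatorname{Re}s>-j/2$. Therefore the order of a pole $s_0$ of $Z$ is at most the number of roots of $b$ in $s_0+\mathbb Z$.

Now take $h=\|\Delta_rA^{-1}\|^{2c_r}$, which is a polynomial in $x$ and $\bar x$. The Jacobian of the coordinates $(A,Y,Y',S)$ is an integer power of $\Delta_r$. Integration over $S$ gives a constant times $\|A^{-1}\|^{-2c_r}$, and this cancels against $h$. So for some integer $l$,
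$$Z(s)=\mathrm{const}\int|\Delta_r(A)|^{2(s+l)}e^{-\|A\|^2}dA=\mathrm{const}\cdot\kappa^s\prod_{j=0}^{r-1}\Gamma(s+l+1+j\theta).$$
Here $\kappa>0$, and $\theta=1,\frac12,2$ in cases (R), (S), (A) respectively. The last equality is the classical integral form of the Cayley identity, see [Ig, Chapter 6].

In cases (R) and (A) the product has poles of order $r$ at large negative integers. In case (S) it has poles of order $\lfloor r/2\rfloor$ at large negative points of $\frac12+\mathbb Z$. ∎

**5.2.** Put $\gamma=2$ in case (S) and $\gamma=1$ otherwise.

**Proposition.** *A root $s_0$ of $b$ such that $\gamma s_0\notin\mathbb Z$ is simple.*

We first recall the Capelli determinant. Put $\partial_{ab}=\partial/\partial x_{ab}$, doubled on the diagonal in case (S) and zero on the diagonal in case (A). The operators
$$E_{ad}=\sum_cx_{ac}\partial_{dc}$$
represent the Lie algebra $\mathfrak g=\mathfrak{gl}(n')$, where $n'$ is the number of rows of $x$. Let $\mathfrak Z$ be the center of $\mathcal U(\mathfrak g)$.

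The coefficients of the Capelli determinant $C(z)\in\mathfrak Z[z]$ generate $\mathfrak Z$. We normalize it to act as $\prod_a(z-\lambda_a+a-1)$ in the module with highest weight $\lambda$. With $E'$ the transpose of $E=(E_{ad})$, the Perelomov–Popov formula [Mo, §7.1] reads
$$1+\operatorname{tr}(z-E')^{-1}=\frac{C(z+1)}{C(z)}. \tag{5.2}$$

*Proof.* Let $\mathcal D[s]$ act on $\operatorname{Hom}(\mathbb C[t],\mathbb C[X])/\mathcal B$, with $s$ acting by composition with $\vartheta$ on the right. Then $b$ is the minimal polynomial of $s$ on the submodule generated by $\pi$. Let $\mathcal N$ be the direct summand of this submodule on which $s-s_0$ is nilpotent, and let $w_0\in\mathcal N$ be the component of $\pi$. We must show that $s=s_0$ on $\mathcal N$.

Let $\mathcal N^k$ be the submodule generated by all vectors $K_{\xi_1}(s)\cdots K_{\xi_k}(s)w_0$ with constant $\xi_j$. We claim that $\mathcal N^r=0$. By the Leibniz rule and Lemma 3.2(a), the operator $K_\xi(d)$ takes a product of $d$ minors to a sum of such products, of total size larger by one. So a product of $r$ operators $K_\xi(d)$ takes $M_r^d$ to the span of the products of $d$ minors of total size $r(d+1)$. These lie in $I^{d+1}$ by (3.1), and Lemma 2.1 gives the claim.

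The layer $\mathcal N^k/\mathcal N^{k+1}$ is generated by vectors $w$ such that
$$K_\xi(s)w=0\ \text{ for all }\xi,\qquad \nabla_xw=(rs+k)w. \tag{5.3}$$
By (3.5) and its $G$-translates,
$$\big((r-i)s+c_i+k\big)M_iw\subset\mathcal DM_{i+1}w,\qquad i=0,\dots,n.$$
Hence the product of these $n+1$ factors annihilates $w$. The factor with $i=r$ is a positive constant. If two factors vanished at $s_0$, we would have $s_0=(c_i-c_j)/(i-j)\in\gamma^{-1}\mathbb Z$, which is excluded. So $s=s_0$ on each layer.

We now separate the layers by the action of $\mathfrak Z$. The operators $K_\xi(s)$ are spanned by
$$K_{ab}=\sum_dx_{db}E_{ad}-\gamma s\,x_{ab}.$$
Put $\beta=m,\ n+1,\ m-1$ in cases (R), (S), (A) respectively. Then $\sum_b\partial_{cb}\circ x_{db}=E_{dc}+\beta\delta_{dc}$, and therefore
$$\sum_b\partial_{cb}K_{ab}=\big((E'+\beta)(E'-\gamma s)\big)_{ca}.$$
Thus the entries of $(E'+\beta)(E'-\gamma s_0)$ annihilate $w$. Multiply this matrix on the left by powers of $E'$ and take traces. By (5.2), every character of $\mathfrak Z/\operatorname{Ann}w$ has the property that
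$$C(z)\ \text{ divides }\ (z+\beta)(z-\gamma s_0)\,C(z+1).$$
It follows that the roots of $C$ form two strings, either of which may be empty:
$$-\beta,\ -\beta-1,\ \dots\qquad\text{and}\qquad\gamma s_0,\ \gamma s_0-1,\ \dots .$$
So the character is determined by the number of non-integer roots of $C$. Call this number its *type*. In particular, $\mathfrak Zw$ is finite-dimensional.

The central element $\operatorname{tr}E$ acts as $\nabla_x$ in case (R) and as $2\nabla_x$ otherwise. By (5.3), the type of a character occurring in $\mathfrak Zw$ determines $k$.

Under the adjoint action of $\mathfrak g$, the algebra $\mathcal D$ is a sum of finite-dimensional modules with integer weights. By Kostant's theorem [Ko], tensoring with such a module preserves $\mathfrak Z$-finiteness and shifts the roots of $C$ by integers. Hence each layer is locally $\mathfrak Z$-finite, and its characters have only the types found on its generators. So different layers have no type in common.

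Decompose $\mathcal N$, as a $\mathfrak Z[s]$-module, according to type. Each summand lies in a single layer of the filtration, so $s=s_0$ on it. ∎

## 6. The monodromy conjecture

**6.1.** Let $I$ be a nonzero proper invariant ideal. Since $\mathbb C[X]$ is multiplicity free, $I$ is generated by finitely many modules $V_\lambda$. We use the notation of 3.3.

For the motivic zeta function, Theorem B means the following. The function is a polynomial in $\mathbb L^{-s}$ divided by a product of factors $1-\mathbb L^{-as-c}$, and in each factor either $a=0$ or $b_I(-c/a)=0$. Here $\mathbb L$ is the class of the affine line.

Let $\widetilde X\to X$ be obtained by blowing up the zero set of $I_1$, and then the strict transforms of the zero sets of $I_2,\dots,I_n$. This is the classical construction of complete collineations, quadrics and skew forms, see [Th]. The variety $\widetilde X$ is smooth and is covered by $G$-translates of the chart (3.2). The equations $y_k=0$ define $n$ invariant divisors with normal crossings. By 3.1, the pullback of $I$ is generated in each chart by the monomials $\Delta_\lambda$, $\lambda\in\Lambda$.

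Put $J(v)=\{k:v_k>v_{k-1}\}$. Let $\widetilde X_J$ be the set of points that lie on the divisors with indices in $J$ and on no others. Divide the points of $\widetilde X(\mathbb Z_p)$ according to the orders $v_k-v_{k-1}$ of the $y_k$. By (3.3), for all but finitely many $p$,
$$Z_p(s)=p^{-\dim X}\sum_{0\le v_1\le\dots\le v_n}\#\widetilde X_{J(v)}(\mathbb F_p)\,(p-1)^{|J(v)|}\,p^{-a(v)s-c(v)}. \tag{6.1}$$
The motivic change of variables formula gives the same expression for the motivic zeta function, with $\mathbb L$ in place of $p$ and classes in place of numbers of points.

**6.2.** *Proof of Theorem B.* Divide the cone $0\le v_1\le\dots\le v_n$ into the relatively open polyhedral cones on which $J(v)$ and $\Lambda(v)$ are constant. They form a rational fan, and $a$ and $c$ are linear on the closure of each cone. The sum (6.1) over the lattice points of one cone is a polynomial in $p^{-s}$ divided by a product of factors
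$$1-p^{-a(v)s-c(v)},$$
where $v$ runs over the generators of its edges. The same holds with $\mathbb L$ in place of $p$. By Proposition 3.3 with $l=0$, it is enough to show that each such $v$ with $a(v)>0$ is essential.

Suppose that it is not. Then there is a nonzero vector $v'$ which is constant on each segment $\Sigma_j$, vanishes on $\Sigma_0$, and is orthogonal to every $\lambda\in\Lambda(v)$. For small $\varepsilon$, the vector $v+\varepsilon v'$ has the same sets $J$ and $\Lambda$ as $v$. Since $v$ spans a one-dimensional cone of the fan, $v'$ is proportional to $v$. Then $a(v)=0$, a contradiction. ∎
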